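\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\def\RR{{\mathbb R}} \def\ZZ{{\mathbb Z}} \def\CC{{\mathbb C}}
\def\HH{{\mathbb H}} \def\TT{{\mathbb T}}
\def\cB{{\mathcal B}} \def\cC{{\mathcal C}} \def\cE{{\mathcal E}}
\def\cL{{\mathcal L}} \def\cS{{\mathcal S}} \def\cW{{\mathcal W}}
\def\tM{{\widetilde M}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\PSL}{PSL}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{The classification of Anosov flows\\ in dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}

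\begin{document}
\maketitle

\begin{abstract}
We classify Anosov flows on closed four-manifolds. Up to reversing time, such a flow is either orbit equivalent to the suspension of a hyperbolic automorphism of the three-torus, or finitely covered by one of the flows that Fenley, Mann and Potrie associate with an invariant sphere-filling curve of a cocompact Kleinian group. We assume nothing about the manifold, the regularity of the invariant foliations, or their leaf spaces. In particular, the manifold is a torus bundle over the circle or is finitely covered by a circle bundle over a hyperbolic three-manifold, and the codimension one foliation of the flow never branches.
\end{abstract}

\section{Introduction}

A non-singular flow $(\varphi^t)$ on a closed manifold $M$ is an \emph{Anosov flow} if $TM$ is the direct sum of the flow direction and of two invariant bundles $E^s$ and $E^u$, which are exponentially contracted in the future and in the past respectively. It has \emph{codimension one} if one of these bundles is a line bundle. This is automatic in dimensions three and four. The main problem of the qualitative theory is to list Anosov flows up to orbit equivalence.

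In dimension three, there are classification theorems for particular manifolds, and a great variety of examples:
\begin{itemize}
\item on torus bundles and on circle bundles, all Anosov flows are algebraic, by work of Plante and Ghys (\cite{Plante,Ghys84});
\item Barbot and Fenley developed a structure theory based on the leaf spaces of the lifted foliations, which often fail to be Hausdorff (\cite{Barbot,Fenley94,Fenley98});
\item after the examples of Franks--Williams and Bonatti--Langevin (\cite{FW,BL}), B\'eguin, Bonatti and Yu showed how to build Anosov flows by gluing hyperbolic plugs (\cite{BBY1}), and how to cut a given flow along transverse tori into plugs with canonical maximal invariant sets (\cite{BBY2}).
\end{itemize}
In higher dimensions, codimension one flows were expected to be rigid. Verjovsky proved that they are transitive (\cite{Verjovsky}), and the conjecture bearing his name predicted that they are suspensions. Ghys and Simi\'c proved it under regularity assumptions on the invariant bundles (\cite{Ghys88,Simic}). In 2026, Fenley, Mann and Potrie disproved it in dimension four (\cite{FMP}). Here is their construction.

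\begin{definition}
\label{d.CT}
Let $G\subset\PSL_2(\CC)$ be a torsion-free cocompact lattice acting minimally on the circle, and let $f:S^1\to\partial\HH^3$ be continuous and equivariant. On each slice $\HH^3\times\{t\}$, flow along the geodesics which end at $f(t)$. The induced flow on $(\HH^3\times S^1)/G$ is called a \emph{Cannon--Thurston flow}.
\end{definition}

These flows are topologically Anosov. They have smooth Anosov models when $f$ is a classical Cannon--Thurston map, and in many other cases (\cite{FMP}). Their discovery reopened the question of whether dimension four is as rich as dimension three.

\begin{problem}
What are the Anosov flows on closed four-manifolds? Can one produce new ones by gluing or surgery, for instance with a branching codimension one foliation?
\end{problem}

We prove that there are no other examples.

\begin{theorem}
\label{t.main}
Let $(\varphi^t)$ be an Anosov flow on a closed connected four-manifold $M$. Reversing time if necessary, assume that $\dim E^u=1$. Then one of the following holds.
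\begin{enumerate}
\item The flow is orbit equivalent to the suspension of a hyperbolic automorphism of $\TT^3$.
\item Its lift to a finite cover of $M$ is orbit equivalent to a Cannon--Thurston flow.
\end{enumerate}
\end{theorem}

The theorem reduces the study of these flows to that of invariant sphere-filling curves of Kleinian groups, which we do not attempt to enumerate. It has the following consequences.

\begin{corollary}
\label{c.main}
Let $(\varphi^t)$ be an Anosov flow on a closed connected four-manifold $M$.
\begin{enumerate}
\item Either $M$ is homeomorphic to a $\TT^3$-bundle over the circle, or a finite cover of $M$ is homeomorphic to a circle bundle over a closed hyperbolic three-manifold.
\item The lifted codimension one weak foliation has leaf space $\RR$.
\item If the flow is not a suspension, no closed hypersurface is transverse to it.
\end{enumerate}
\end{corollary}

In the language of \cite{BBY2}, item~3 says that the core of the flow is either empty or the whole manifold.

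\medskip

Let us describe the proof. The strong stable leaves are self-similar planes, and the unstable foliation defines partial maps between them. We try to give these planes an invariant conformal structure. The obstruction is the degeneration of a sequence of discrete moduli. For a flow which is not a suspension, we establish four things.
\begin{itemize}
\item[--] The unstable holonomy is uniformly incomplete: a unit ball can only be transported for a bounded time (Section~\ref{s.holonomy}).
\item[--] If the moduli do not degenerate, the holonomy maps are M\"obius transformations, and the flow is a Cannon--Thurston flow up to a finite cover (Section~\ref{s.conformal}).
\item[--] If they degenerate, a stable leaf contains a large family of arcs, none of which is ever cut by the boundary of the domain of a holonomy map (Section~\ref{s.arcs}).
\item[--] Such a family cannot exist (Section~\ref{s.strips}).
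\end{itemize}

Several ideas come from earlier work. Uniformization from a modulus bound follows Bonk--Kleiner and Bourdon--Kleiner (\cite{BK,BoK}), and the invariant conformal structure is that of Sullivan and Tukia (\cite{Tukia}). Looking for a transverse projective structure goes back to Ghys (\cite{Ghys95}), and our discreteness argument adapts Carri\`ere's work on Riemannian flows (\cite{Carriere}). The comparison of nearby leaves in Proposition~\ref{p.bounded} is modelled on \cite{Fenley98}.

The beginning of Section~\ref{s.arcs} borrows from the recent proof of Cannon's conjecture (\cite{OA}). We take from it the extraction of a limit function along record scales, its straightening, and the fact that the level sets of its translates cannot cross. That proof then uses a group acting on a compact sphere. Here we only have partially defined maps, and the moduli do degenerate for some suspensions, so the rest of our argument is different. We do not use Cannon's conjecture itself.

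\section{Holonomy between stable leaves}
\label{s.holonomy}

In this section we fix notation and prove that the holonomy of a flow which is not a suspension is uniformly incomplete. Until the end of Section~\ref{s.strips}, we assume that $\dim E^u=1$ and that $E^s$ and $E^u$ are oriented. By structural stability we may assume that the flow is smooth. We work in the universal cover $\tM$, with deck group $\Gamma$. The letters $C$ and $c$ denote positive constants which may change from line to line.

We call \emph{leaves} the lifted weak stable leaves, \emph{horospheres} the lifted strong stable leaves, and \emph{threads} the lifted weak unstable leaves. We use the following classical facts (see \cite{Verjovsky}).
\begin{itemize}
\item The flow is transitive, so both weak foliations are minimal in $M$.
\item A thread meets a leaf along at most one orbit. The space $\cL$ of leaves is an oriented simply connected one-manifold, possibly non-Hausdorff.
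\item The stabilizer of a leaf is trivial or infinite cyclic. A non-trivial element of it preserves exactly one orbit, and shifts the horospheres by a non-zero flow time. The analogous statement holds for threads.
\end{itemize}
The threads meeting a leaf $L$ form a topological plane, the \emph{plane of $L$}. These planes are open sets covering the space $\cW$ of all threads. Thus $\cW$ is an oriented, possibly non-Hausdorff surface on which $\Gamma$ acts, and holonomy maps become identity maps.

The leaves met by a thread $x$ form an open interval $I(x)\subset\cL$. We say that $x$ \emph{survives to $t$} if $t\in I(x)$. For a compact interval $J\subset\cL$, the set
$$U(J)=\{x\in\cW: J\subset I(x)\}$$
is open in the plane of each leaf of $J$.

Choose the metric and the time scale so that $\varphi^t$ contracts lengths in horospheres by at least $e^{-t}$ for $t\geq0$, and so that closed unit balls of horospheres are discs. For $x\neq y$ in a horosphere, put $d(x,y)=e^T$, where $T$ is the time at which their distance in the horosphere equals $1$. This is a distance, following Hamenst\"adt \cite{Ham}, and $\varphi^t$ multiplies it by $e^{-t}$. Its closed balls are discs. By compactness there is $Q$ such that a ball of radius $r$ contains at most $C(r/\rho)^Q$ points which are $\rho$-separated, for $\rho\leq r$.

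The choice of a horosphere thus gives a distance on the plane of a leaf. A point $p$ of the leaf determines the unit ball $B(p)$ of its own horosphere, which we view as a set of threads. Its concentric dilates are $\lambda B(p)=B(\varphi^{\log\lambda}p)$. Every ball is of this form, and we say that two balls are \emph{at bounded distance} when the corresponding points of $\tM$ are.

The strong unstable leaves carry the Margulis measures (\cite{Margulis}), which vary continuously, have no atoms, have full support, and are multiplied by $e^{ht}$ under $\varphi^t$. For an interval $J$ of leaves met by the thread of $p$, let $\ell_p(J)=\ell_{B(p)}(J)$ be the measure of the corresponding arc of the strong unstable leaf of $p$. Then $\ell_{\lambda B}=\lambda^h\ell_B$. We say that $J$ is \emph{short at $B$} if it contains the leaf of $B$ and $\ell_B(J)\leq1$. After multiplying the measures by a large constant, the local product structure gives:

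\begin{fact}
\label{f.short}
If $J$ is short at $B=B(p)$, then $\overline B\subset U(J)$, and $\ell_q(J)/\ell_p(J)\in[\frac12,2]$ for $q$ in the unit ball around $p$. Let $p'$ be the point of the strong unstable leaf of $p$ lying in a leaf of $J$. The identity map from $B$ to the horosphere of $p'$ is $2$-bi-Lipschitz.
\end{fact}

The next lemma has no analogue in dimension three.

\begin{lemma}
\label{l.filling}
If a Jordan curve in the plane of a leaf of $J$ lies in $U(J)$, so does the disc that it bounds. In particular, the complement of $U(J)$ in this plane has no compact component.
\end{lemma}

\begin{proof}
The curve bounds a compact disc $D_t$ in the plane of each $t\in J$. For $t'$ near $t$, the disc $D_t$ lies in the plane of $t'$ by Fact~\ref{f.short}. Hence $D_{t'}=D_t$, and $D_t$ does not depend on $t$.
\end{proof}

We say that the flow is a \emph{product} if every thread meets every leaf. The following is known (see \cite{Barbot} in dimension three).

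\begin{proposition}
\label{p.product}
A product flow has a global cross-section.
\end{proposition}

\begin{proof}
Here $\cL=\RR$. Suppose that $g\neq1$ fixes two leaves. The thread of the invariant orbit of the first leaf meets the second leaf in another invariant orbit, which is impossible.

Solodov's theorem (see \cite{Navas}) states that a minimal group of increasing homeomorphisms of $\RR$, whose non-trivial elements have at most one fixed point, is conjugate to an affine group. Let $F(p)$ be the logarithm of the affine length of the interval $J$ which starts at the leaf of $p$ and has $\ell_p(J)=1$. Then $F\circ g-F$ is constant for each $g\in\Gamma$, and $F$ decreases strictly along orbits. So $-F$ defines a cohomology class which is positive on every invariant probability measure. By Schwartzman's theorem \cite{Schwartzman}, there is a cross-section.
\end{proof}

We now show that the boundary of $U(J)$ cannot be lost all at once.

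\begin{lemma}
\label{l.growth}
Let $J$ have endpoints $L$ and $L'$, in either order. Let $\Omega$ be a component of $U(J)$ which is not the whole plane of $L$. Assume that $\ell_B(J)$ is bounded over the balls $B$ of $L$ with $2B\subset\Omega$. Let $x\in\Omega$ and $r=d(x,\partial\Omega)$.

Then the component of $x$ in $\Omega\cap B(x,4r)$ contains a sequence which converges to some $z\in\partial\Omega$ in the plane of $L$, and to some $z'$ in the plane of $L'$. The thread $z'$ does not meet $L$, and $z$ misses a leaf in the interior of $J$.
\end{lemma}

\begin{proof}
Let $X$ be the complement of $U(J)$ in the plane of $L$, and let $\eta=1/100$. Consider the points which can be joined to $x$ inside $B(x,3r)$ by a path staying at distance at least $\eta r$ from $X$. Let $E$ be the set of those which are at distance exactly $\eta r$ from $X$.

There is a point $w\in E\cap\overline B(x,r)$. By Lemma~\ref{l.filling}, $X$ meets the connected set $B(x,3r)\setminus\overline B(w,r/4)$, which contains $x$. So this set contains a second point of $E$. We call these two points the children of $x$, and iterate. We get a binary tree of points $x_\nu$. The $2^k$ balls $B(x_\nu,\eta^kr)$ of generation $k$ are disjoint and contained in $\Omega$. Every ray of the tree converges to a point of $\partial\Omega$.

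By hypothesis, $J$ is short at a fixed fraction of each of these balls. Moreover a parent is joined to each child by a chain of boundedly many balls of comparable sizes at which $J$ is short. So, in the plane of $L'$, we get balls $B(x_\nu,r_\nu)$ which are disjoint within a generation. The radii of a parent and a child are comparable, and the distance between their centres is at most $C$ times these radii.

Normalize the radius at the root to be $1$, and put $D_\nu=1+d(x_\nu,x)$ in this plane. In generation $k$ we have $D_\nu\leq C^k$. Counting in each dyadic annulus around $x$, at most $Cks^{-Q}$ vertices of generation $k$ satisfy $r_\nu\geq sD_\nu$. Take $s=2^{-k/(2Q)}$. By the Borel--Cantelli lemma, $\sum r_\nu/D_\nu$ converges along almost every ray. Along such a ray $D_\nu$ is bounded, so $x_\nu$ converges to some $z'$.

If $z$ and $z'$ met a common leaf, they would be two limits of one sequence in a plane. They would be equal and belong to $U(J)$, which is false. Since $z'$ meets all leaves near $L'$, the last assertion follows.
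\end{proof}

\begin{proposition}
\label{p.bounded}
If the flow is not a product, there is $T$ such that $\ell_B(J)\leq T$ whenever $B$ is a ball of a leaf of $J$ and $B\subset U(J)$.
\end{proposition}

\begin{proof}
Write $L(p)$ for the leaf of $p$, and $I^+(p)$ for the set of leaves at or above $L(p)$ met by the thread of $p$. Let $K$ be the set of points $p$ such that $I^+(p)\subset I(x)$ for every $x$ in the plane of $L(p)$. This set is closed, and invariant under $\Gamma$ and the flow. We use one observation, which follows from the definition.
\begin{itemize}
\item[$(*)$] Let $p,p'\in K$, and suppose that the thread of each meets the leaf of the other. Then $I^+(p)$ and $I^+(p')$ agree above these two leaves. Hence the thread of $p'$ meets $L(p)$ inside $K$.
\end{itemize}

Suppose that the conclusion fails, say for intervals lying above the ball. Flowing backwards, we get points $p_n$ and intervals $J_n$ starting at $L(p_n)$, with $nB(p_n)\subset U(J_n)$ and $\ell_{p_n}(J_n)\geq n$. Any limit of translates of $p_n$ belongs to $K$. So $K$ is non-empty.

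\medskip
\noindent\textit{Claim. $K=\tM$.}
\smallskip

Otherwise $K$ contains no leaf, by minimality. Take $p\in K$ and a point of $L=L(p)$ outside $K$. The thread of that point meets a leaf $t$ with $I^+(p)=[L,t)$. Let $J=[L,t]$, and let $\Omega$ be a component of $U(J)$.

We have $\partial\Omega\subset K$. Indeed, a boundary thread outside $K$ would meet an upper endpoint $t'\neq t$ of $[L,t)$. Nearby threads of $\Omega$ would then meet both $t$ and $t'$.

Let us check the hypothesis of Lemma~\ref{l.growth}. If it fails, there are $b_n\in L$ with $2B(b_n)\subset\Omega$ and $\ell_{b_n}(J)\to\infty$. Enlarging the balls, we may assume that some $v_n\in K$ lies at distance $2$ from $b_n$. Choose $g_n\in\Gamma$ such that $g_nb_n\to b$ and $g_nv_n\to v\in K$ along a subsequence. By $(*)$, the interval $g_n[L,t)$ agrees with $I^+(v)$, apart from a small initial segment. If $b$ were not in $K$, its thread would go beyond $I^+(v)$, and $\ell_{b_n}(J)$ would be bounded. So $b\in K$. By $(*)$ again, the thread of $b$ meets $g_nL$ inside $K$ for large $n$. But this thread belongs to $g_n\Omega$, a contradiction.

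Lemma~\ref{l.growth} now gives a point of $\partial\Omega$ which misses a leaf of $[L,t)$. This contradicts $p\in K$, and proves the claim.

\medskip
So, for every $J$, the set $U(J)$ is empty or is the whole plane of the lower endpoint. If the conclusion of the proposition held for intervals lying below the ball, we could apply Lemma~\ref{l.growth} to such an interval. The point $z'$ would contradict what we just said. So the conclusion fails in both directions, and the claim holds in both directions. All threads meeting a given leaf then meet the same leaves. By connectedness, the flow is a product.
\end{proof}

Covering a ball by boundedly many balls at which $J$ is short, we obtain:

\begin{corollary}
\label{c.distortion}
Assume that the flow is not a product. Let $B$ be a ball of a leaf of $J$ with $2B\subset U(J)$. In the plane of any leaf of $J$, the set $B$ lies between two concentric balls which are at uniformly bounded distance from $B$.
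\end{corollary}

The last lemma of this section will be used in Section~\ref{s.strips}.

\begin{lemma}
\label{l.model}
Assume that the flow is not a product. Let $v$ be a continuous non-constant function on a ball of a leaf $L$. There are numbers $m<m'$, a leaf $\tau>L$, and in this ball an arc $c$ and a path $c^*$, such that:
\begin{enumerate}
\item $c$ survives to $\tau$; the function $v$ equals $m$ and $m'$ at the endpoints of $c$, and lies in $(m,m')$ elsewhere on $c$;
\item $c^*$ joins a point of $c$ to a thread which does not survive to $\tau$, and $v\in(m,m')$ on $c^*$.
\end{enumerate}
\end{lemma}

\begin{proof}
Only countably many numbers are values of local extrema. So there is an arc $\gamma$ from $y_-$ to $y_+$, with $v(y_\pm)=a_\pm$ and $v(\gamma)=[a_-,a_+]$, where $a_-<a_+$ are not such values. Choose balls $O_\pm$ around $y_\pm$ with $\sup_{O_-}v<a_+$ and $\inf_{O_+}v>a_-$.

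Let $t$ increase through the leaves to which $\gamma$ survives, and put $U_t=U([L,t])$. The distance from $\gamma$ to the complement of $U_t$ tends to $0$. Indeed, otherwise Proposition~\ref{p.bounded} would show that each thread of $\gamma$ meets an upper endpoint of this interval of leaves. That endpoint would be locally constant along $\gamma$, and $\gamma$ would survive beyond it.

Let $O_\pm(t)$ be the component of $y_\pm$ in $O_\pm\cap U_t$. Put $a(t)=\inf_{O_-(t)}v<a_-$ and $b(t)=\sup_{O_+(t)}v>a_+$. These functions are monotone and right-continuous.

Suppose first that there are $m<a_-$ and $m'>a_+$ with $a(t)<m$ and $b(t)>m'$ for all $t$. Choose $\tau$ so that a point outside $U_\tau$ is very close to $\gamma$. Extend $\gamma$ inside $O_\pm(\tau)$ until it first reaches the values $m$ and $m'$. The extended path contains the required arc $c$. Together with a short path to the chosen point, it also provides $c^*$.

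Otherwise we may assume that $a(t)\to a_-$. Choose $t>L$ such that $a(t')<a(t)$ for all $t'<t$. Then $O_-(t)$ has a boundary point in $O_-$. Apply Lemma~\ref{l.growth} near this point. We get a thread $z\in O_-\cap\overline{O_-(t)}$ which does not survive to some $\tau<t$. Choose $m\in(a(\tau),a(t))$ and $m'\in(\sup_{O_-}v,a_+)$. Join $y_-$ to the level $m$ inside $O_-(\tau)$, to the level $m'$ along $\gamma$, and to $z$ through $O_-(t)$ and a small ball around $z$. These three paths contain $c$ and $c^*$.
\end{proof}

\section{Flows whose stable leaves can be uniformized}
\label{s.conformal}

The aim of this section is to prove Theorem~\ref{t.main} when the discrete moduli do not degenerate. We first define them.

Given a horosphere, let $\cB_j$ be the set of balls of radius $e^{-j}$ centred on a maximal $\frac12e^{-j}$-separated set. We call them \emph{net balls}. For a real or circle-valued function $v$ on a set $Z$, put
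$$V^p_j(v)=\sum_{B\in\cB_j,\ B\subset Z}(\osc_Bv)^p,$$
where oscillations are computed on a lift. Balls are connected. So, away from the boundary of $Z$, these sums change by a bounded factor if we change the net or multiply the radii by a bounded factor.

For a ball $B$, let $Z(B)=\overline{100B}\setminus B$. An \emph{angle function} is a continuous map $v:Z(B)\to\RR/\ZZ$ of degree one. Its sums $V_j^p(v)$ are computed with $B$ normalized to have radius $1$. For $n\geq0$ let
$$e_n=\inf V_n^2(v)>0,$$
the infimum being over all balls, nets and angle functions.

\begin{proposition}
\label{p.conformal}
If $\inf e_n>0$ and the flow is not a product, a finite cover of the flow is orbit equivalent to a Cannon--Thurston flow.
\end{proposition}

We assume these hypotheses until the end of the section. For the facts about quasiconformal maps used below, see \cite{AIM}.

\begin{lemma}
The surface $\cW$ has a $\Gamma$-invariant complex structure. The plane of each leaf $L$ is biholomorphic to $\CC$, by a map $z_L$ which is quasisymmetric uniformly in $L$.
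\end{lemma}

\begin{proof}
Give a horosphere the Riemannian metric pulled back by $\varphi^{-n}$. It has bounded geometry, and its unit balls are the $d$-balls of radius $e^{-n}$. Let $B$ have radius $e^{-k}$ with $k\leq n-3$. The conformal angle of the annulus $200B\setminus\overline{B/2}$ is harmonic, and its Dirichlet energy is the modulus of this annulus. Interior estimates for harmonic functions bound $e_{n-k}$ by a multiple of this energy. So all these annuli have modulus at least $c$.

The horosphere is therefore parabolic. Let $f_n$ be a conformal map onto $\CC$, normalized at two fixed points. By the inequalities of Gr\"otzsch and Teichm\"uller, there is $\lambda$ such that, when $d(x,z)\geq Ce^{-n}$,
$$d(x,y)\leq d(x,z)/\lambda\quad\Longrightarrow\quad|f_n(x)-f_n(y)|\leq\tfrac12|f_n(x)-f_n(z)|.$$
If $d(x,y)\leq s\,d(x,z)$, join $x$ to $y$ by steps of size $d(x,z)/(2\lambda)$, whose number is bounded in terms of $s$. Compare each step with the farther of the two points $x,z$. This bounds $|f_n(x)-f_n(y)|/|f_n(x)-f_n(z)|$ in terms of $s$. For small $s$, iterating the implication gives a bound which tends to $0$ with $s$, once $n$ is large. So a subsequence converges to a uniformly quasisymmetric homeomorphism onto $\CC$.

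In these charts, holonomy maps and deck transformations are uniformly quasiconformal, by Fact~\ref{f.short} applied at small balls. Choose a countable invariant family of leaves whose planes cover $\cW$. At almost every thread, the conformal structures given by their charts and by all the translates of these charts form a uniformly bounded subset of the hyperbolic plane. As in \cite{Tukia}, its circumcentre defines a bounded invariant measurable conformal structure. The measurable Riemann mapping theorem finishes the proof.
\end{proof}

\begin{lemma}
The coordinates $z_L$ differ locally by M\"obius transformations.
\end{lemma}

\begin{proof}
For $J=[t,t']$, let $S_J$ be the Schwarzian derivative of $z_{t'}$ with respect to $z_t$. It is a holomorphic quadratic differential on $U(J)$, and is additive in $J$. At a point $p\in\tM$, we measure it in the affine coordinate of $L(p)$ for which $B(p)$ has outer radius $1$.

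Let $J$ start at $L(p)$ with $\ell_p(J)=1$. Cut it into $k$ equal intervals $J_i$, with initial points $p_i$ on the strong unstable leaf of $p$. Put $\lambda=k^{1/h}$, so that $J_i$ is short at $\lambda B(p_i)$. Let $R_i$ be the outer radius of this ball in the coordinate normalized at $p_i$. The numbers $R_i$ tend to infinity uniformly with $k$. The Kraus--Nehari bound for univalent functions and Cauchy's inequality give
\begin{equation}
\label{e.nehari}
|S_{J_i}(p_i)|\leq CR_i^{-2},\qquad|S'_{J_i}(p_i)|\leq CR_i^{-3}.
\end{equation}

\noindent\textit{Claim. $\sum_iR_i^{-2}\leq C$.}
\smallskip

Move each point $\varphi^{\log\lambda}p_i$ by some $g_i\in\Gamma$ into one of finitely many small boxes, and consider one box. The sets $g_iB(p_i)$ lie in a fixed ball of a fixed leaf, where they have area comparable to $R_i^{-2}$. If two of them share a thread, then $g_ip_i$ and $g_jp_j$ are at bounded distance, because that thread is contracted in the past. So $g_j^{-1}g_i$ takes boundedly many values. Each element of $\Gamma$ occurs for boundedly many indices, because a lifted strong unstable leaf crosses a small box only once. The sets therefore have bounded overlap, and the claim follows.

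\medskip
So, for each thread $x$, the map $J\mapsto S_J(x)$ is a non-atomic complex measure on $I(x)$, of locally uniformly bounded variation. Its total variation is an area density in $x$. Integrating, we get a locally finite $\Gamma$-invariant measure on the space of orbits. It defines a finite flow-invariant measure on $M$. Assume that this measure is not zero.

Let $J_p$ be the interval of length $1$ centred at $p$. Let $\psi(p)\leq1$ be the ratio of $|S_{J_p}(p)|$ to the total variation on $J_p$. By the differentiation theorem for measures, $\psi(\varphi^tp)\to1$ for almost every $p$ as $t\to+\infty$. By invariance, $\psi=1$ almost everywhere.

Hence there are a ball $B$ and an interval $J$, short at $B$, with the following properties. The differential $S_J$ is non-zero, and $S_{J'}/S_J\geq0$ for all $J'\subset J$ on a subset of $B$ of positive area. These quotients are meromorphic, hence constant. So $S_{J'}=\nu(J')S_J$ on $B$, where $\nu$ is a non-atomic probability measure on $J$.

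Write $S_J=\phi_t\,dz_t^2$ in normalized coordinates. By Koebe's theorem, $|\phi'_t|$ depends continuously on $t$. By \eqref{e.nehari} and the claim, the Riemann sums of $\int|\phi_t'(x)|\,d\nu(t)$ tend to $0$, for each $x\in B$. So $\phi_t$ is a non-zero constant for every $t$ in the support of $\nu$. For two such leaves, $z_{t'}$ is then an affine function of $z_t$, and $\nu([t,t'])=0$. This is absurd. So all Schwarzian derivatives vanish.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.conformal}]
We get a developing map $D:\tM\to\partial\HH^3$, constant on threads and equivariant under a representation $\rho:\Gamma\to\PSL_2(\CC)$. It identifies the plane of a leaf $t$ with the complement of a point $f(t)$. The map $f$ is continuous by Fact~\ref{f.short}.

For $p$ in the leaf $t$, use an upper half-space model with $f(t)=\infty$. Send $p$ to the point above $D(p)$ whose height is the outer radius of $D(B(p))$. This defines an equivariant continuous bijection $\tM\to\HH^3\times\cL$, which is a homeomorphism by invariance of domain. So $\cL$ is Hausdorff, that is $\cL=\RR$. The orbits in $\HH^3\times\{t\}$ are the geodesics ending at $f(t)$.

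If $\rho(\Gamma)$ fixed a point $\xi\in\partial\HH^3$, then $D^{-1}(\xi)$ would be empty by minimality. So $f$ would be constant and the flow would be a product. Since $\rho(\Gamma)$ acts cocompactly on $\HH^3$, it is therefore discrete or dense in $\PSL_2(\CC)$.

Let us exclude density. Fix $o\in\HH^3$, and a compact subset of $\HH^3\times\RR$ whose interior meets every $\Gamma$-orbit. Let $|g|$ be the least number of its translates which cover the vertical segment from $(o,0)$ to $(o,g0)$. Call $g$ small if $\rho(g)$ moves $o$ by at most $1$. Properness and cocompactness give three facts:
\begin{itemize}
\item at most $CN$ small elements satisfy $|g|\leq N$;
\item $|g^{-1}|\leq C|g|$ for small $g$;
\item $|g_1\cdots g_n|\leq C\sum|g_i|$ when all the partial products are small.
\end{itemize}
Let $K$ be a large integer. If $\rho(\Gamma)$ is dense, choose $g_1$ and $g$ with images very close to the identity, such that $\rho(g)$ is loxodromic and has no common fixed point with $\rho(g_1)$. Put $g_{n+1}=[g_n,g]$. Writing $\rho(g)$ as a diagonal matrix, one sees that no $\rho(g_n)$ is trivial. Their distances to the identity decrease at each step by a factor much smaller than $1/K$. Also $|g_n|=O(A^n)$, with $A$ independent of $K$. So the $K^n$ products $g_1^{k_1}\cdots g_n^{k_n}$, with $0\leq k_i<K$, are small, distinct, and of size $O(A^n)$. For $K>A$ this contradicts the first fact.

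So $\rho(\Gamma)$ is a cocompact lattice. Passing to a subgroup of finite index, we make it torsion-free. The kernel of $\rho$ acts freely, properly and cocompactly on $\RR$, so the quotient is a circle. The lattice acts minimally on this circle, and $f$ descends to it. This is the situation of Definition~\ref{d.CT}.
\end{proof}

\section{Degenerate moduli and arcs which are never cut}
\label{s.arcs}

Throughout this section we assume that $\inf e_n=0$. A continuous function is \emph{monotone} if it satisfies the maximum and minimum principles on the relatively compact open subsets of its domain. Our goal is the following.

\begin{proposition}
\label{p.arcs}
There are a closed ball $\Delta$ in the plane of a leaf $L_0$, a continuous function $u:\Delta\to[0,1]$ which is monotone in the interior, and a dense set of values in $(0,1)$, called \emph{regular}, with the following properties.
\begin{enumerate}
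\item For regular $a$, the level set $\{u=a\}$ meets the interior of $\Delta$ in a single cross-cut $\alpha_a$, which separates $\{u<a\}$ from $\{u>a\}$.
\item For regular $a$ and $g\in\Gamma$, the function $u\circ g$ is constant on every subarc of $\alpha_a$ which $g$ maps into the interior of $\Delta$.
\item For regular $a$, the interval $I(x)$ is the same for all $x\in\alpha_a$.
\item At most $C\sigma^{-4}$ net balls $B$ satisfy $10^5B\subset\Delta$ and $\osc_Bu>\sigma$.
\end{enumerate}
\end{proposition}

The proof has three ingredients:
\begin{enumerate}
\item a first limit function, whose translates generate a class $\cE$ of functions with non-crossing level sets;
\item a second limit, extremal in $\cE$, which satisfies an additive modulus inequality (Lemma~\ref{l.parallel});
\item a counting argument which deduces item~3 from this inequality (Lemma~\ref{l.uncut}).
\end{enumerate}

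We use two operations on functions.

\emph{Straightening.} This is Lebesgue's procedure, in the form used in \cite{OA}. Given two closed sets $E_0,E_1$, put
$$F(x)=\inf_{\gamma:x\to E_0}\max_\gamma v,\qquad v^*(x)=\sup_{\gamma:x\to E_1}\min_\gamma F,$$
where $\gamma$ ranges over paths. We apply it to the lift of an angle function, with $E_0=E_1$ the boundary. We also apply it to a function $0\leq v\leq1$ on a disc, with $v=i$ on a boundary arc $E_i$.

By concatenation of paths, neither step increases the oscillation on a connected set. If $v^*(x)>a$, a nearly optimal path joins $x$ to $E_1$ inside $\{v^*>a\}$. If $v^*(x)<a'<a$, follow a path towards $E_0$ until $F\leq a'$. Up to that point $v^*\leq v^*(x)$, and from there one reaches $E_0$ inside $\{F<a\}$. So $x$ is joined to $E_0$ inside $\{v^*<a\}$. In particular $v^*$ is monotone.

Finally, $F$ is locally constant where $F>v$, and $v^*$ is locally constant where $v^*<F$. So $v^*=v$ except at local extrema of $v^*$.

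\emph{Cutting off.} Let a closed region of an annulus be bounded, inside the annulus, by arcs on which $v\leq a$ and arcs on which $v\geq a'>a$. Truncate $v$ to $[a,a']$ on this region, reduce it modulo $a'-a$, and extend it by a constant. This gives a continuous circle-valued function on the annulus.

\begin{definition}
Let $v,v'$ be continuous real or circle-valued functions on open subsets of planes of leaves. They are \emph{dependent} if, for all but countably many $a$, the function $v'$ is constant on every continuum of $\{v=a\}$ which lies in an open disc contained in both domains.
\end{definition}

\begin{lemma}
\label{l.dependent}
Dependence is symmetric. If $v,v'$ are not dependent, there are a compact disc and a non-degenerate rectangle such that, for every pair uniformly close to $(v,v')$, the image of the disc contains the rectangle.
\end{lemma}

\begin{proof}
Suppose that uncountably many values $a$ fail. By separability, two of the continua, at levels $a<a'$, lie in one compact disc and meet the same two small balls, with $v'\leq b$ on one ball and $v'\geq b'>b$ on the other. Let $s\in(b,b')$. By unicoherence of the disc, some component of $\{v'=s\}$ separates the balls. It meets both continua, so $v$ takes all values of $[a,a']$ on it. This proves symmetry. The same argument applies to nearby functions.
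\end{proof}

For a family $\cS$ of functions, let $\cS'$ be the family of all functions dependent with every member of $\cS$. It is stable under restrictions, sums, locally uniform limits and straightening, because these preserve constancy on a continuum. It is also stable under cutting off. Indeed, if a continuum is not contained in the region, each component of its intersection with the region reaches one of the bounding arcs.

\begin{lemma}
\label{l.compact}
Let $\cC$ be the class of all angle functions, or of those belonging to $\cS'$ for some $\Gamma$-invariant $\cS$. Let $p_m\to p>0$, let $w^m_j\geq0$ be weights, and let $v_m\in\cC$ satisfy $\sum_jw_j^mV_j^{p_m}(v_m)\leq E_m$, with $E_m>0$. Assume that there is $c>0$ such that, for each $k\geq0$ and all large $m$,
$$\sum_jw^m_{j+k}V_j^{p_m}(v)\geq cE_m\qquad\text{for all }v\in\cC.$$
After straightening, translating and extracting a subsequence, $v_m$ converges locally uniformly on an open annulus to a monotone map $v$ of degree one. The measures $\mu_m$ which give mass $w^m_j(\osc_Bv_m)^{p_m}/E_m$ to the centre of each $B\in\cB_j$ converge to a finite measure $\mu$. For each ball $B$ of radius $e^{-k}$ with $200B$ inside the annulus,
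\begin{equation}
\label{e.morrey}
(\osc_Bv)^p\leq C\mu(Z(B)).
\end{equation}
\end{lemma}

\begin{proof}
Translate so that the balls defining the $v_m$ converge, and straighten. By monotonicity, two arcs cross $Z(B)$ on which $v_m$ is, up to an arbitrarily small error, at most its infimum and at least its supremum over $B$. Cut off $v_m$ between these arcs and normalize. We get an element of $\cC$, so $(\osc_Bv_m)^{p_m}\leq C\mu_m(Z(B))$ for large $m$.

A very small ball is surrounded by many disjoint annuli of this form, and $\mu_m$ has mass at most $1$. So the $v_m$ are equicontinuous on compact sets, and the lemma follows.
\end{proof}

Choose indices $n_m$ with $e_{n_m}\to0$ and $e_{n_m}\leq e_k$ for all $k\leq n_m$. Apply the lemma to all angle functions, with $p_m=2$, $E_m=2e_{n_m}$, and a single non-zero weight $w^m_{n_m}=1$. Call the limit $u_0$.

Any two translates of $u_0$ are dependent. Indeed, the corresponding translates of $v_m$ map a compact disc onto a set whose area is at most the sum of the products of their oscillations over $\cB_{n_m}$. By the Cauchy--Schwarz inequality and Fact~\ref{f.short}, this sum is $O(e_{n_m})$. We conclude by Lemma~\ref{l.dependent}.

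Let $\cS$ be the set of translates of $u_0$, and put $\cE=\cS''$. Since $\cS\subset\cS'$, we have $\cS\subset\cE\subset\cS'$. So $\cE$ is $\Gamma$-invariant, and \emph{any two members of $\cE$ are dependent}.

We say that a continuum \emph{crosses} $Z(B)$ if it meets both components of the complement. Below, families of continua depend measurably on the level. They are provided by von Neumann's selection theorem.

\begin{lemma}
\label{l.parallel}
There are $q\in[1,2]$, a closed ball $\Delta_0$ in the plane of a leaf $L_0$, a non-constant monotone real function $u\in\cE$ defined near $\Delta_0$, and a finite measure $\mu$, which satisfy \eqref{e.morrey} with exponent $q$ and have the following property.

Let $B$ be a ball of any leaf $L$. For finitely many indices $i$, let $g_i\in\Gamma$ and let $A_i$ be a measurable set of values. For $a\in A_i$, let $\kappa_{i,a}\subset\Delta_0\cap\{u=a\}$ be a continuum such that $g_i\kappa_{i,a}$ lies in the plane of $L$ and crosses $Z(B)$. Put $K_i=\bigcup_a\kappa_{i,a}$. If the sets $g_iK_i$ are pairwise disjoint, then
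\begin{equation}
\label{e.parallel}
\Big(\sum_i|A_i|\Big)^q\leq C\sum_i\mu(K_i),
\end{equation}
where $C$ does not depend on any of these data.
\end{lemma}

\begin{proof}
We use slowly varying weights, as in Patterson's construction, so that changes of scale cost nothing in the limit.

Let $q$ be the infimum of the exponents $p$ such that $V_j^p(v)$ grows subexponentially for some angle function $v\in\cE$. Cutting off $u_0$ and using \eqref{e.morrey}, we get $q\leq2$. Every concentric circle has variation at least $1$, so $V^1_j\geq ce^j$ and $q\geq1$.

Let $p_m=q-1/m$. By H\"older's inequality, there are $s_m>0$ tending to $0$ such that $\sum_je^{-s_mj}V_j^{p_m}$ is finite for some angle function in $\cE$. Let $E(m,R)$ be the infimum, over angle functions in $\cE$, of
$$\sum_jw_jV_j^{p_m},\qquad w_j=\min(1,Re^{-s_mj}).$$
Suppose that $E(m,R)$ stays bounded as $R\to\infty$. Then Lemma~\ref{l.compact} applies, since $V_0^{p_m}\geq c$. Cutting off the limit gives an angle function in $\cE$ with $\sum_jV_j^{p_m}<\infty$. This contradicts $p_m<q$.

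So we can choose $R_m$ with $E_m=2E(m,R_m)\to\infty$. The weights satisfy $w_{j+k}/w_j\to1$ uniformly in $j$, for each $k$. Lemma~\ref{l.compact} gives functions $v_m$, a limit and a measure $\mu$. Let $u$ be a lift of the limit near a ball $\Delta_0$ on which it is not constant.

Let us prove \eqref{e.parallel}. Discard the countably many levels with non-empty interior. By monotonicity, the continua $\kappa_{i,a}$ then do not separate the plane, so they have arbitrarily small disc neighbourhoods. By Lusin's theorem, we may assume that $A_i$ is compact and that $\kappa_{i,a}$ is continuous in $a$. Choose compact neighbourhoods $G_i$ of the $K_i$, of nearly the same measure, such that the $g_iG_i$ are disjoint and lie in the plane of $L$.

Cover $A_i$, up to a set of small measure, by finitely many disjoint short intervals $[a,a']$ with endpoints in $A_i$. For each of them, the continua $g_i\kappa_{i,a}$ and $g_i\kappa_{i,a'}$ lie in one disc inside $g_iG_i$, and meet the same two small balls, one on each side of $Z(B)$. So this disc contains a quadrilateral with two opposite sides close to the two continua, and with the other two sides in those balls.

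Cut off $v_m\circ g_i^{-1}$ in this quadrilateral, at levels slightly inside $[a,a']$. Its lift is a multivalued function on $Z(B)$ with period close to $\pm(a'-a)$. Add all these functions, with signs making the periods positive. The sum has a period $P$ which is at least $\sum|A_i|$, up to a small error. Dividing by $P$ gives an angle function in $\cE$.

The sets where the summands vary are at a mutual distance bounded below independently of $m$. So, below a fixed scale, each ball sees only one summand. Below a fixed scale, Fact~\ref{f.short} also shows that the map from $G_i$ to the plane of $L$ is locally a similarity composed with a $2$-bi-Lipschitz map. The ratios of these similarities stay in a compact set, so they change the weights by factors tending to $1$. The finitely many remaining scales contribute $O(1)$. Therefore
$$P^{p_m}E_m/2\leq CE_m\sum_i\mu_m(G_i)+O(1),$$
with a uniform constant $C$. Divide by $E_m$ and let $m\to\infty$.
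\end{proof}

\begin{lemma}
\label{l.levels}
For almost every $a$, every non-degenerate continuum in $\Delta_0\cap\{u=a\}$ is an arc, and each $u\circ g$ is constant on the subarcs where it is defined. If translates of two such arcs, lying in the interior of $\Delta_0$, meet at a point interior to both, they coincide near this point.
\end{lemma}

\begin{proof}
Suppose that, for $a$ in a set $A$, there are $k$ disjoint continua of level $a$ crossing a given annulus. Then \eqref{e.parallel} gives $(k|A|)^q\leq C$. So almost every level contains only finitely many disjoint continua of diameter greater than any given $\varepsilon>0$. Its continua are therefore locally connected.

By Moore's theorem \cite{Moore}, a family of disjoint triods in the plane is countable. A level containing a Jordan curve has non-empty interior. A locally connected continuum with no triod and no Jordan curve is an arc or a point. This gives the first assertion, and the second holds because $u$ and $u\circ g$ are dependent.

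Near a common point, both arcs thus lie in one level set without triods, so they coincide.
\end{proof}

\begin{lemma}
\label{l.uncut}
For almost every $a$, the interval $I(x)$ is constant along each arc of level $a$ in the interior of $\Delta_0$.
\end{lemma}

\begin{proof}
Suppose not. By separability, there are an interval $J$ with endpoint $L_0$, a ball $B$ such that $J$ is short at $10^6B$, and a set $A$ of positive measure, with the following property. For each $a\in A$, an arc $\gamma_a$ of level $a$ goes from $B$ to the complement $X$ of $U(J)$, and lies in $U(J)$ except for its last point.

Shrinking $A$, we assume that Lemma~\ref{l.levels} applies to its elements. We also assume that $\mu$, restricted to $u^{-1}(A)$, equals $\int_A\mu_a\,da$, where the $\mu_a$ are carried by the level sets and have uniformly bounded mass.

\medskip
\noindent\textit{Step 1. Bringing the ends of the arcs together.}
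\smallskip

Let $\varepsilon>0$. The set $G$ of points of $U(J)$ sufficiently close to $X$ has $\mu(G)<\varepsilon$. Cover $U(J)$ by net balls $D$ such that $J$ is short at $10^4D$ and $\ell_D(J)\geq c$. Their radii tend to $0$ near $X$. So each $\gamma_a$ meets such a ball with $10^4D\subset G\setminus10^6B$.

By compactness of $M$, there is a finite family of balls $B_*$, in leaves $L_*$, independent of $\varepsilon$, with the following property. For each $D$ there are $g\in\Gamma$ and a member of the family such that
$$L_*\in gJ,\qquad gD\subset B_*,\qquad200B_*\subset g(10^4D).$$
Keep a subset of $A$, of measure at least $c$ independently of $\varepsilon$, which uses a single $B_*$ and finitely many balls $D_i$. Write it as $\bigsqcup A_i$, with corresponding elements $g_i$.

For $a\in A_i$, the arc $g_i\gamma_a$ without its last point lies in the plane of $L_*$. Let $\beta_a$ be a component of its intersection with $200B_*$ which meets $B_*$. By Lemma~\ref{l.levels}, two of the arcs $\beta_a$ are disjoint or equal. Call two levels equivalent when their arcs are equal. Each class is finite. By \eqref{e.parallel},
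\begin{equation}
\label{e.transversal}
\text{a set of levels meeting each class at most once has measure at most }C\varepsilon^{1/q}.
\end{equation}

Choose a point on each arc $\beta_a$, depending only on the class. From this point, follow $g_i\gamma_a$ back to its origin in $g_iB$. There are two possible directions. By Lemma~\ref{l.levels}, the arcs of one class going in one direction are nested. Rank them from the shortest to the longest, breaking ties arbitrarily. When it exists, let $a^{(k)}$ be the level whose rank is $k$ less than the rank of $a$.

\medskip
\noindent\textit{Step 2. Counting the copies of $B$ along an arc.}
\smallskip

Let $a\in A_i$ and $b=a^{(k)}\in A_j$. Choose two subarcs of $\gamma_b$, before $\beta_b$ is reached, which cross $Z(B)$ and $Z(e^6B)$ and stay close to these annuli. The element $g_i^{-1}g_j$ maps them into $\gamma_a$. Fix $\delta>0$, and call $k$ bad for $a$ if both images have $\mu_a$-measure at least $\delta$.

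A pair of points, one in each image, determines the position and the size of $g_jB$ in the plane of $L_*$ up to a bounded error. So it determines $g_j$, and then $j$, up to boundedly many choices. Integrating against $\mu_a\otimes\mu_a$, we see that at most $C\delta^{-2}$ integers are bad for $a$.

Fix $K$ much larger than $\delta^{-2}$, and then $\varepsilon$ very small. By \eqref{e.transversal}, the levels of rank at most $K$ have measure at most $CK\varepsilon^{1/q}$. So there is $k\leq K$ which is not bad for a set of levels $a$ of measure at least $c$. For half of this set, the image of small measure comes from the same annulus $Z$.

Apply \eqref{e.parallel} to these images, grouped according to the pair $(i,j)$, with the elements $g_j^{-1}g_i$ and the annulus $Z$. The translated arcs are disjoint, since they lie at the distinct levels $a^{(k)}$. We get $c\leq C\delta$, with constants independent of $\delta$. This is absurd.
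\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.arcs}]
Take a closed ball $\Delta$ in the interior of $\Delta_0$ on which $u$ is not constant. By monotonicity, $u$ is not constant on $\partial\Delta$. Truncate and rescale $u$ so that it equals $0$ and $1$ on two boundary arcs, and straighten it. Call a value regular if it comes from a level to which Lemmas~\ref{l.levels} and~\ref{l.uncut} apply, and is not the value of a local extremum of the new function.

A regular level set is contained in a level set of the old function. It separates the two boundary arcs, so it contains a cross-cut which separates them. The sets $\{u<a\}$ and $\{u>a\}$ are connected, and each point of the level is in the closure of both. This gives item~1. Items~2 and~3 follow from the two lemmas.

For a ball as in item~4, \eqref{e.morrey} gives $\mu(Z(B))\,\mu(Z(e^6B))\geq c\sigma^{2q}$. A pair of points belongs to $Z(B)\times Z(e^6B)$ for boundedly many net balls $B$. Since $q\leq2$, item~4 follows.
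\end{proof}

\section{Strips bounded by arcs which are never cut}
\label{s.strips}

It remains to show that the function of the previous section occurs only for suspensions.

\begin{proposition}
\label{p.strips}
If there is a function $u$ as in Proposition~\ref{p.arcs}, the flow is a product.
\end{proposition}

Here is the idea. The complement of $U(J)$ can enter a thin strip between two level arcs only from its ends, so it advances along the strip as $J$ grows. Two translates of the strip which start alike must follow each other. We show that these two facts force the strip to be periodic in the limit, so that its width varies exponentially. But the width cannot vary exponentially.

\begin{proof}[Proof of Proposition~\ref{p.strips}]
Assume that the flow is not a product. Constants below may depend on $u$, but not on the small parameter $\sigma$.

\medskip
\noindent\textit{Step 1. A local picture which occurs with positive frequency.}
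\smallskip

Give a net ball in $\Delta$, with centre $x$, the weight $d(x,\partial\Delta)^{Q+1}$. For each $A$, the balls with radius at least $d(x,\partial\Delta)/A$ have finite total weight. Let $N(\sigma)$ be the total weight of the net balls with $\osc_Bu>\sigma$. Then $N(\sigma)\leq C\sigma^{-4}$ and $N(\sigma)\to\infty$ as $\sigma\to0$. So we may neglect all balls except those which are very small compared with their distance to $\partial\Delta$. By nearly maximizing $\sigma^5N(\sigma)$ on intervals $(0,\sigma_0]$, we get a sequence $\sigma\to0$ with
\begin{equation}
\label{e.doubling}
N(s\sigma)\leq2s^{-5}N(\sigma)\qquad\text{for all }s\leq1.
\end{equation}

Call a net ball $B$ a \emph{cell} if $\osc_{10B}u\leq\sigma<\osc_{100B}u$. The balls $4B$ have bounded overlap, and the total weight of the cells is at most $CN(\sigma)$.

Conversely, let a ball of radius $r$ have oscillation greater than $\sigma$. By monotonicity, so does each concentric circle of radius between $r$ and $2r$. These circles are covered by cells of radius at most $r$. Integrating over the circles gives
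$$\sigma r\leq C\sum(\osc_Bu)\cdot\mathrm{radius}(B),$$
the sum being over those cells. Divide by $\sigma r$ and sum over all such balls. Each cell appears with geometrically decreasing coefficients. So the sum over all cells of their weight multiplied by $\osc_Bu/\sigma$ is at least $cN(\sigma)$. Hence the cells with $\osc_Bu\geq c\sigma$ have weight at least $cN(\sigma)$.

By \eqref{e.doubling} and Markov's inequality, half of this weight is carried by cells such that, for all $k$, the ball $4B$ contains at most $C2^{6k}$ net balls of oscillation greater than $2^{-k}\sigma$. A tiny ball of large oscillation lies in many larger ones. So, for these cells, the functions $(u-a_B)/\sigma$ are equicontinuous on $2B$ after rescaling, where $a_B\in\sigma\ZZ$ is close to $u(B)$. Up to $\Gamma$, they form a precompact family, and its limits are non-constant.

Apply Lemma~\ref{l.model} to each limit $(B(p_*),v_*)$, obtaining $m,m',\tau,c,c^*$. Put $\theta=(m'-m)/100$. Call a value \emph{inner} if it lies in the middle third of $[m,m']$, and \emph{central} if it lies in the middle ninth. Let the \emph{core} of $c$ be the smallest subarc containing the origin of $c^*$ and all points where $v_*$ lies in the middle half. Choose $\varepsilon<\theta/10$ such that $v_*\in[m+4\varepsilon,m'-4\varepsilon]$ on the core and on $c^*$.

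By compactness, and along a subsequence, one such model serves for a family of cells of weight at least $cN(\sigma)$. We may also take the balls $4B$ of this family to be disjoint. For each of its cells there is $g_B\in\Gamma$ such that:
\begin{itemize}
\item $g_BB$ is very close to $B(p_*)$, and $g_B^{-1}(c\cup c^*)\subset2B$;
\item on a fixed neighbourhood of $c\cup c^*$, the function $(u\circ g_B^{-1}-a_B)/\sigma$ is within $\varepsilon$ of $v_*$;
\item a fixed neighbourhood of $c$ survives from $g_BL_0$ to $\tau$.
\end{itemize}

\medskip
\noindent\textit{Step 2. Long strips.}
\smallskip

Group the chosen cells according to $a_B$. For one group, put $v=(u-a_B)/\sigma$. Let $S$ be the strip between two regular level arcs, with $v$-levels in $(m+\varepsilon,m+2\varepsilon)$ and $(m'-2\varepsilon,m'-\varepsilon)$. We call these arcs the sides of $S$.

Each arc $g_B^{-1}c$ contains a cross-cut of $S$, joining the two sides, which contains the translated core. These cross-cuts are disjoint. Number them $c_j$ in their order along $S$. Let $g_j$ be the corresponding elements, $r_j$ the radii of the cells, and $t_j=g_j^{-1}\tau$. Let $P_j$ be the part of $S$ between $c_j$ and $c_{j+1}$, or beyond $c_j$ for the last one.

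By item~3 of Proposition~\ref{p.arcs}, both sides survive to every $t_j$. In particular the $t_j$ are totally ordered. By Lemma~\ref{l.filling},
\begin{equation}
\label{e.trap}
\text{the part of $S$ between $c_i$ and $c_k$ survives to }\min(t_i,t_k).
\end{equation}
For $i<j<k$, this part contains $g_j^{-1}c^*$, whose endpoint does not survive to $t_j$. So $t_j>\min(t_i,t_k)$. Thus the sequence $(t_j)$ first increases and then decreases.

Let $x\in S$ have inner value. Let $w(x)$ be its distance to $\partial S$, and $w_\theta(x)\leq w(x)$ its distance to the union of $\partial S$ and $\{|v-v(x)|\geq\theta\}$. Fix a small constant $\kappa>0$. Let $n_j\geq1$ be the number of net balls which contain a point $x\in P_j$ of inner value, and have radius between $\kappa w_\theta(x)/10$ and $\kappa w(x)$. We say that these balls are \emph{counted} in $P_j$.

A ball is counted in boundedly many $P_j$, and a bounded dilate of it has oscillation at least $\theta\sigma$. Every point of $P_j$ with inner value is joined to $c_j$ or $c_{j+1}$ through such points. So the balls counted in $P_j$ are connected to both adjacent cells by chains with bounded steps. Consequently $\delta_j=\log(r_{j+1}/r_j)$ is an integer with $|\delta_j|\leq Cn_j$, and the points of $P_j$ with inner value lie within distance $C^{n_j}r_j$ of $c_j$.

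Weights are asymptotically constant along bounded chains. So \eqref{e.doubling} shows that, for each $A$ and small $\sigma$, the weighted mean of $\min(n_j,A)$ is at most $C$, with $C$ independent of $A$.

Pick a chosen cell at random according to its weight, and let $\sigma\to0$. The sequence $(n_j,\delta_j)$ seen from this cell converges in law, along a subsequence, to a stationary process with $\mathbb En_0<\infty$. We include the sign of $t_{j+1}-t_j$ in the process. By stationarity, this sign is constant almost surely. Take an ergodic component with finite mean, and orient the strips so that $t_j$ increases. Every finite word of positive probability is \emph{realized} by consecutive cross-cuts of a strip, whose cells are arbitrarily small compared with their distance to $\partial\Delta$.

The part of a regular level arc after its last point on $c_i$ will be called a \emph{forward arc} at $c_i$.

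\medskip
\noindent\textit{Claim 1. Take a forward arc with central value at a cross-cut $c_i$ of one strip. Translate it by $g_j^{-1}g_i$ to a cross-cut $c_j$ of the same or another strip. Suppose that an initial part of it lies in a plane which also contains the portion of the second strip between $c_j$ and some $c_k$, $k>j$. Then it enters this portion and can leave it only through $c_k$. Until then, the function $v$ of the second strip is constant on it, and within $2\varepsilon$ of its original value.}
\smallskip

The translation matches the two copies of $c$ and preserves orientation. So the arc starts on the core, on the forward side. The function is constant on it by item~2 of Proposition~\ref{p.arcs}, so it cannot reach the sides. A return to $c_j$ would occur on the core, hence would be a return to $c_i$ before translation. This proves the claim. The same statement holds in the backward direction.

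\medskip
\noindent\textit{Step 3. The drift $\mathbb E\delta_0$ is zero.}
\smallskip

Suppose that it is negative; otherwise argue backwards. By the ergodic theorem, a typical sequence has $n_j=o(j)$, while $r_j$ decreases exponentially. So there is $R$ such that, in any realization of an initial word, the points of $P_0\cup\dots\cup P_j$ with inner value lie within $Rr_0$ of $c_0$.

Take realizations of longer and longer words, and translate each by its element $g_0$. After extraction, the interval between any two of the translated leaves is short at a ball much larger than $RB(p_*)$. In one fixed realization, take two forward arcs at $c_0$ with distinct central values. Follow them until they are much farther than $R$ from $c_0$. These are disjoint compact arcs.

By Claim~1, both arcs meet the last cross-cut of every other realization. The diameters of these cross-cuts tend to $0$, a contradiction.

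\medskip
\noindent\textit{Step 4. Comparing a strip with its translates.}
\smallskip

Fix a generic sequence of the process, and realize a very long initial word by $c_0,\dots,c_N$. For $i\leq N/2$, put $G_i=g_i^{-1}g_0$, so that $G_it_0=t_i$. By \eqref{e.trap}, the plane of $t_i$ contains two discs:
\begin{itemize}
\item the part $\Sigma$ of $S$ between $c_i$ and $c_N$, with the function $v$ and the cross-cuts $c_{i+l}$;
\item the image $\Sigma'$ under $G_i$ of the part between $c_0$ and $c_N$, with the function $v'=v\circ G_i^{-1}$ and the cross-cuts $c'_l=G_ic_l$.
\end{itemize}
Let $\Sigma[l]$ and $\Sigma'[l]$ be their portions up to the $l$-th cross-cut. Put $n(l)=n_i+\dots+n_{i+l-1}$ and $n'(l)=n_0+\dots+n_{l-1}$.

In this plane, each cross-cut has a neighbourhood which is a copy of the model with bounded distortion. In particular, its core lies at distance comparable to its diameter from the sides of its strip. If $\kappa$ is small, the double of each ball counted in $\Sigma$ survives to $t_i$, so Corollary~\ref{c.distortion} applies to it. The same holds for $\Sigma'$.

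\medskip
\noindent\textit{Claim 2. Suppose that $k$ of the cross-cuts $c'_l$ each contain a point $x\in\Sigma[j]$ at which $v$ and $v'$ are inner, and a point of $\Sigma$ at which $v$ differs from $v(x)$ by at least $\theta$. Then $k\leq Kn(j)$, for a constant $K$. The same holds with the two discs exchanged.}
\smallskip

In the plane of $t_i$, the smallest counted ball at $x$ has diameter at most $C\diam c'_l$. Suppose that several cross-cuts give the same counted ball. Their mutual distances are then at most $C$ times each of their diameters. Their diameters are comparable, since the distance to the sides of $\Sigma'$ is $1$-Lipschitz. They have disjoint neighbourhoods of proportional size, so there are boundedly many. This proves the claim.

\medskip
\noindent\textit{Claim 3. Suppose that $j>Kn'(k)$ and $N>Kn(j)$, with $k\geq1$ and $j<N/2$. Then $c'_k$ contains a point $y\in\Sigma[j]$, at which $v$ and $v'$ are inner, such that $\Sigma$ contains the ball of radius $c\diam c'_k$ around $y$. Moreover some counted ball containing $y$ is at bounded distance from $G_ig_k^{-1}p_*$.}
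\smallskip

Take four forward arcs at $c_i$, with central values at least $3\theta$ apart. By Claim~1, they can leave $\Sigma'$ only through $c'_N$. If two of them did so before reaching $c_{i+j}$, Claim~2 would give $N\leq Kn(j)$. So three of them reach $c_{i+j}$ inside $\Sigma'$. We stop them there. The function $v'$ is constant on each, with values more than $2\theta$ apart.

If one of the three did not meet $c'_k$, it would stay in $\Sigma'[k]$. Claim~2, with the discs exchanged, would give $j\leq Kn'(k)$. So all three meet $c'_k$. Let $y$ be such a point on the middle arc.

A ball around $y$, of radius comparable to $\diam c_k'$, lies in $\Sigma'$, avoids $c_i$, and satisfies $|v'-v'(y)|<\theta$. It therefore avoids the two outer arcs, and does not contain $c_{i+j}$. Consider a much smaller concentric ball. Either it stays in the region bounded by the outer arcs, $c_i$ and $c_{i+j}$, or it meets the core of $c_{i+j}$. In the second case $\diam c_{i+j}\geq c\diam c'_k$, and this core is far from $\partial\Sigma$. In both cases the smaller ball lies in $\Sigma$.

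Transport half of this ball to $L_0$ by Corollary~\ref{c.distortion}. Its radius there is at most $Cw(y)$. It is at least $cw_\theta(y)$, because $v$ varies by more than $\theta$ on $c_k'$. This proves the claim.

\medskip
\noindent\textit{Step 5. Many translates of the model along the strip.}
\smallskip

Let $k_0$ be large, and $N$ much larger. We have $n'(2k_0)\leq Ck_0$. By Markov's inequality, for most $i\leq N/2$, Claim~3 applies to all $k\in[k_0,2k_0]$ with one value $j\leq Ck_0$.

For fixed $i$ the elements $G_ig_k^{-1}$ are distinct. So at most $Cn(l)$ values of $k$ give a point $y$ in $\Sigma[l]$. Averaging, we find a constant $\Lambda$, a single $k$, and at least $cN$ indices $i$, such that $y$ lies in some $P_j$ with
$$2k_0/\Lambda\leq j-i\leq\Lambda k_0/2.$$
We call $\gamma_i=G_ig_k^{-1}$ a \emph{mark} of this $P_j$. Marks are distinct, so $P_j$ has at most $Cn_j$ of them. With $\zeta=g_kt_0$, we have
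\begin{equation}
\label{e.marks}
\gamma_i\zeta=t_i.
\end{equation}

Keep a definite proportion of the marks, and move each point $y$ slightly inside its ball. We may then assume that $y=\gamma_iy_*$ for one thread $y_*\in c$, independent of $k_0$ along a subsequence. The point $q_i\in L_0$ of this thread, at the scale of the counted ball, is at bounded distance from $\gamma_ip_*$. Moreover $\ell_{q_i}([L_0,t_i])\leq C$, by Proposition~\ref{p.bounded}.

Let $\epsilon_j$ be the length of $[t_{j-\Lambda k_0},t_{j-k_0/\Lambda}]$, measured at the $j$-th cell. The whole interval $[L_0,t_j]$ has bounded length there. When $k_0$ ranges over the powers of $\Lambda^3$, these intervals have disjoint interiors. So we can let $k_0\to\infty$ and $N\to\infty$ in such a way that the mean of $\epsilon_j$ tends to $0$.

Add to the process $(n_j,\delta_j)$ the number of marks of $P_j$ and the number $\epsilon_j$. Take a stationary limit of the empirical distributions. In the limit $\epsilon_j=0$. Marks occur with positive probability, because the $n_j$ of a generic sequence are uniformly integrable. By the ergodic theorem and Step~3, there is a sequence of shifted realizations whose limit has the following properties:
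\begin{itemize}
\item $\epsilon_0=0$;
\item marks have positive density among the indices $j\geq0$;
\item $n_j=o(j)$ and $\log(r_j/r_0)=o(j)$.
\end{itemize}

\medskip
\noindent\textit{Step 6. The contradiction.}
\smallskip

Translate each of these realizations so that its cell of index $0$ is close to $B(p_*)$. After extraction, the marks of each $P_j$ become constant elements of $\Gamma$. The leaf $L_0$ converges to a leaf $L$, and $\zeta$ converges in $I(y_*)$ to some $\zeta_\infty$.

Since $\epsilon_0=0$, the leaves $t_i$ attached to all these marks converge to a single leaf $s$. There is no ambiguity from non-separated leaves. Indeed, each mark is joined to the cell by a bounded chain of balls at which $[L_0,t_i]$ has bounded length. So Fact~\ref{f.short} extends the holonomy along this chain a definite amount beyond this interval.

Let $\gamma_0,\gamma_1,\dots$ be the marks in the limit. Let $q_l\in L$ be the corresponding points, and $H_l$ the logarithms of the radii of the balls $B(q_l)$. The properties above give $H_l=o(l)$.

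By \eqref{e.marks}, each $\gamma_l\gamma_0^{-1}$ fixes $s$. So these elements are distinct members of a cyclic group. Put $\eta=\gamma_1\gamma_0^{-1}$. Both $L$ and $\eta^{-1}L$ meet the thread $\gamma_0y_*$. So the sequence $(\eta^{-j}L)$ is monotone in $\cL$.

Restrict to one coset of $\langle\eta\rangle$, choose a new base mark $\gamma_0$ in it, and replace $\eta$ by its inverse if necessary. We get a set of indices $l$, of positive upper density, with $\gamma_l=\eta^{k_l}\gamma_0$ for distinct integers $k_l\geq0$. In particular $\limsup k_l/l>0$.

The leaves $\eta^{-k_l}L$ lie in a compact subinterval of $I(\gamma_0y_*)$, by the length bound of Step~5. Hence so does the whole sequence $(\eta^{-j}L)_{j\geq0}$. It converges there to a leaf $L_\infty$ fixed by $\eta$.

Let $q(t)$ be the point of the strong unstable leaf of $q_0$ in the leaf $t$. Let $T(t)$ be the flow time from the horosphere of $q(t)$ to that of $\eta\,q(\eta^{-1}t)$. This function is continuous, and $T(L_\infty)\neq0$, because $\eta$ is a non-trivial element fixing $L_\infty$.

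The points $q_l$ and $\eta^{k_l}q(\eta^{-k_l}L)$ lie on the same orbit, and both are at bounded distance from $\gamma_lp_*$. A lifted orbit crosses a small box only once, so they differ by a bounded flow time. Therefore
$$H_l=\sum_{j<k_l}T(\eta^{-j}L)+O(1)=k_lT(L_\infty)+o(k_l).$$
This contradicts $H_l=o(l)$.
\end{proof}

We can now assemble the pieces.

\begin{proof}[Proof of Theorem~\ref{t.main}]
Pass to a finite regular cover on which $E^s$ and $E^u$ are orientable.

If the flow is a product, this cover has a cross-section by Proposition~\ref{p.product}. So it carries a closed one-form which is positive on the flow. Averaging over the deck group, we get such a form on $M$, hence a cross-section. The return map is a codimension one Anosov diffeomorphism of a three-manifold. By the theorem of Franks and Newhouse (\cite{Franks,Newhouse}), it is conjugate to a hyperbolic automorphism of $\TT^3$.

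If the flow is not a product, then $\inf e_n>0$ by Propositions~\ref{p.arcs} and~\ref{p.strips}. Proposition~\ref{p.conformal} then gives the second alternative.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.main}]
Items~1 and~2 hold for both models. In a Cannon--Thurston flow, a multiple of each periodic orbit is freely homotopic to a negative multiple of a periodic orbit (\cite[Section~3]{FMP}). A closed transverse hypersurface has non-negative intersection number with every periodic orbit, so it meets none of them. Periodic orbits are dense, and item~3 follows.
\end{proof}

\end{document}
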